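\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{mcor}[mthm]{Corollary}
\newtheorem{mqu}[mthm]{Question}

\def\RR{\mathbb{R}}
\def\HH{\mathbb{H}}
\def\AdS{\mathbb{A}\mathrm{d}\mathbb{S}}
\def\SO{\mathrm{SO}}
\def\Id{\mathrm{Id}}
\def\Vol{\mathrm{Vol}}
\def\vol{\mathrm{vol}}
\def\cof{\mathrm{cof}}
\def\detone{\mathrm{det}_1}
\def\la{\langle}
\def\ra{\rangle}
\renewcommand{\d}{\mathrm{d}}

\title[Volume of AdS manifolds of any dimension]{Sharp volume inequalities for globally hyperbolic anti-de Sitter manifolds of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Anti-de Sitter manifolds, volume, Morse inequalities, rigidity}
\subjclass{53C50, 53C24, 57R70}

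\begin{document}

\begin{abstract}
We bound the volume of a maximal globally hyperbolic Cauchy-compact anti-de Sitter manifold of any dimension from below, in terms of the boundary of its convex core and of its Euler characteristic, and we describe the equality cases. In dimension $3$ this is the theorem of Mondello and Tholozan. In odd dimension at least $5$, the optimal bound by the Euler characteristic alone is one half of the Fuchsian value. In dimension at least $5$ we also determine the manifolds on which the volume can be made arbitrarily small, and we prove an analogue of Wang's finiteness theorem.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a Lorentzian manifold of dimension $d+1\geq 3$ and constant curvature $-1$, which we always take to be space and time oriented. It is a \emph{MGHC anti-de Sitter manifold} if it is globally hyperbolic, has a compact Cauchy hypersurface, and is maximal with these properties. The simplest examples are the quotients of
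\begin{align*}
&\HH^d\times(-\tfrac\pi2,\tfrac\pi2), &&-\d r^2+\cos^2(r)\,g_{\HH^d}~,\\
&\HH^p\times\HH^q\times(0,\tfrac\pi2), &&-\d t^2+\cos^2(t)\,g_{\HH^p}+\sin^2(t)\,g_{\HH^q}~,
\end{align*}
where $p,q\geq1$ and $p+q=d$. They are called respectively \emph{Fuchsian} and \emph{split of type $(p,q)$}. Set
\[c_d:=\int_{-\pi/2}^{\pi/2}\cos^d(r)\,\d r~,\qquad \kappa_{2m}:=\frac{\pi^{m+1}}{m!}~.\]
The Fuchsian manifold over a closed hyperbolic manifold $\mathcal H$ has volume $c_d\Vol(\mathcal H)$, which equals $\kappa_d|\chi(\mathcal H)|$ when $d$ is even.

For $d=2$, Mondello and Tholozan \cite{MT} answered a question of \cite{survey} by proving that $\Vol(M)\geq\pi^2|\chi(M)|$ in genus at least $2$, with equality only in the Fuchsian case. They left two problems in higher dimension. The first is the conjecture that Fuchsian manifolds still minimize the volume when the Cauchy hypersurface is homeomorphic to a closed hyperbolic manifold $\mathcal H$, that is,
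\begin{equation}\label{eq:conj}
\Vol(M)\geq c_d\Vol(\mathcal H)~.
\end{equation}
(It is printed in \cite{MT} with the constant $c_2=\pi/2$, but the equality case requires $c_d$.) The second is to find, for a closed $d$-manifold $C$, the value of
\[v(C):=\inf\{\Vol(M)\mid M\text{ MGHC anti-de Sitter, homeomorphic to }C\times\RR\}~.\]

Our main result extends their theorem to all dimensions and all topologies. Let $a(M)$ be the limit, as $t$ increases to $\pi/2$, of the volume of the level $t$ of the cosmological time. When $\pi_1(M)$ is word-hyperbolic, $a(M)$ is the $d$-dimensional volume of the future boundary of the convex core.

\begin{mthm}\label{thm:main}
Let $M$ be a MGHC anti-de Sitter manifold of dimension $d+1\geq3$. Then
\[\Vol(M)\geq c_d\,a(M)~,\]
with equality if and only if $M$ is Fuchsian. If $d$ is even, then also
\[\Vol(M)\geq \tfrac12\,\kappa_d\,|\chi(M)|+\tfrac12\,c_d\,a(M)~,\]
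with equality if and only if $M$ is Fuchsian or split of type $(p,q)$ with $p$ and $q$ even.
\end{mthm}

For $d=2$ the boundary of the convex core is a hyperbolic surface \cite{Mess}, so both statements reduce to the theorem of \cite{MT}. In higher dimension we obtain the following cases of the conjecture.

\begin{mcor}\label{cor:conj}
Assume that the Cauchy hypersurface of $M$ is homeomorphic to a closed hyperbolic $d$-manifold $\mathcal H$.
\begin{enumerate}
\item If $d$ is even, then $\Vol(M)\geq\frac12c_d\,(\Vol(\mathcal H)+a(M))$.
\item If the future or past boundary of the convex core is isometric to $\mathcal H$, then \eqref{eq:conj} holds, with equality only if $M$ is Fuchsian.
\item Inequality \eqref{eq:conj} holds for every bending of $\mathcal H$ along disjoint two-sided totally geodesic hypersurfaces \cite{JM}, whatever the sizes and signs of the angles.
\end{enumerate}
\end{mcor}

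The volume of anti-de Sitter $3$-manifolds was studied earlier in \cite{BB,BST}. In higher dimension, Mazzoli and Viaggi \cite{MV} bounded it below by a non-sharp multiple of the simplicial volume. The proof in \cite{MT} relies on the uniformization of surfaces. Ours combines two different ingredients.
\begin{itemize}
\item The volume of the part of $M$ where the cosmological time is less than $\pi/2$ is given by a Steiner formula. For $d=2$ this is classical, see \cite{BB} and \cite[Section 4.1]{survey}.
\item The remaining volume is estimated by a Morse inequality (Proposition \ref{prop:morse}), which is the main new tool. It is modelled on Demailly's holomorphic Morse inequalities \cite{Dem}, and is close in spirit to the Morse inequalities for measured foliations \cite{CF}.
\end{itemize}

We turn to $v(C)$. For even $d$, the $3$-dimensional theorem suggests the bound $v(C)\geq\kappa_d|\chi(C)|$. It fails by a factor of exactly $2$ in general, and it fails even for word-hyperbolic groups.

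\begin{mthm}\label{thm:euler}
Let $d\geq4$ be even. Every closed $d$-manifold $C$ satisfies
\[v(C)\geq\tfrac12\,\kappa_d\,|\chi(C)|~.\]
Equality holds for compact quotients of $\HH^p\times\HH^q$ by lattices of $\SO_0(p,1)\times\SO_0(q,1)$ with $p,q\geq 2$ even. It also holds for $C=\partial(X\times Y)$, where $X$ and $Y$ are compact oriented hyperbolic manifolds of dimensions $d-1$ and $2$ with non-empty totally geodesic boundary.

Moreover, there are closed $4$-manifolds $C$ with word-hyperbolic fundamental group such that $v(C)<\frac34\kappa_4\,\chi(C)$.
\end{mthm}

The last examples come from Coxeter groups of the kind used by Lee and Marquis \cite{LM}, and from the bending of cone-manifolds in \cite{MST}. Our final result holds in both parities.

\begin{mthm}\label{thm:finite}
Let $d\geq4$.
\begin{enumerate}
\item There is $\varepsilon_d>0$ with the following property. If $C\times\RR$ is homeomorphic to a split manifold of type $(d-1,1)$, then $v(C)=0$. Otherwise $v(C)\geq\varepsilon_d$.
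\item For each $V$, the MGHC anti-de Sitter $(d+1)$-manifolds with word-hyperbolic fundamental group and volume at most $V$ fall into finitely many diffeomorphism types.
\item If $\pi_1(C)$ is word-hyperbolic and $v(C)<\infty$, then the infimum $v(C)$ is attained.
\end{enumerate}
\end{mthm}

Part (2) answers, in Lorentzian signature, a question raised in the introduction of \cite{MV}.

We do not prove \eqref{eq:conj} in general. The examples of Theorem \ref{thm:euler} show that a proof for $d=4$ has to use more about $\mathcal H$ than its Euler characteristic and the word-hyperbolicity of its fundamental group. They also raise the following question.

\begin{mqu}
For even $d\geq 4$, what is the infimum of $v(C)/|\chi(C)|$ over closed $d$-manifolds with word-hyperbolic fundamental group?
\end{mqu}

\subsection*{Structure of the paper}
Section \ref{sec:background} contains background on Cauchy hypersurfaces and on the cosmological time. The Morse inequality is proved in Section \ref{sec:morse}, and Theorem \ref{thm:main} and Corollary \ref{cor:conj} are deduced in Section \ref{sec:comparison}. Sections \ref{sec:examples} and \ref{sec:finite} prove Theorems \ref{thm:euler} and \ref{thm:finite}.

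\section{MGHC manifolds and their cosmological time}\label{sec:background}

In this section we fix notation, collect three integral formulas for Cauchy hypersurfaces, and describe the level sets of the cosmological time.

Let $\AdS^{d+1}=\{z\in\RR^{d,2}\mid\la z,z\ra=-1\}$. We use two standard facts \cite{Mess,ABBZ,Barbot,MST}.

First, $M=\Gamma\backslash\Omega$, where $\Gamma\subset\SO_0(d,2)$ is discrete and
\[\Omega=\{z\in\AdS^{d+1}\mid\la z,\xi\ra<0\text{ for all }\xi\in\Lambda\}~.\]
Here $\Lambda$ is a topological $(d-1)$-sphere of isotropic rays with pairwise non-positive products. It is the boundary at infinity of $\Omega$, and also of the lift $\tilde S$ of any spacelike Cauchy hypersurface $S$.

Second, an equivariant spacelike immersion into $\AdS^{d+1}$ of a connected covering of a closed $d$-manifold is an embedding, and realizes that manifold as a Cauchy hypersurface of a MGHC manifold.

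\subsection{Cauchy hypersurfaces}

Let $S$ be a spacelike Cauchy hypersurface, with future unit normal $N$ and shape operator $B=-\nabla N$. By Gauss's equation, the sectional curvature of a tangent plane is $-1$ minus the determinant of the restriction of the quadratic form $B$ to that plane. The normal exponential map
\[(p,r)\longmapsto\cos(r)\,p+\sin(r)\,N(p)\]
has Jacobian $\det L_r$, where
\[L_r:=\cos(r)\,\Id-\sin(r)\,B~.\]
For $z\in\AdS^{d+1}$ let $f_z:=-\la z,\cdot\ra$, regarded as a function on $\tilde S$. Then
\begin{equation}\label{eq:gradient}
|\nabla f_z|^2=f_z^2-1+\la z,N\ra^2~.
\end{equation}
A point $p$ is critical for $f_z$ if and only if $z=\cos(r)p+\sin(r)N(p)$ for some $r$. The critical value is then $\cos(r)$ and the Hessian is $L_r$.

We shall need hypersurfaces of class $C^{1,1}$, for which $B$ is bounded and defined almost everywhere. We write $\cof$ for the cofactor endomorphism.

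\begin{lemma}\label{lem:formulas}
Let $S$ be a $C^{1,1}$ spacelike Cauchy hypersurface of $M$.
\begin{enumerate}
\item $S$ is a $C^1$ limit of smooth ones whose shape operators $B_k$ are uniformly bounded and tend to $B$ almost everywhere. If the eigenvalues of $B$ lie in $[-1,1]$, one can arrange that $\|B_k\|\leq1+o(1)$.
\item For all constants $\alpha,\beta$, the tensor $\cof(\alpha\Id+\beta B)$ is weakly divergence-free.
\item If $d=2m$, then $\int_S\int_0^\pi\det L_r\,\d r=(-1)^m\kappa_d\,\chi(S)$.
\item $\Vol(M)\leq\int_S\int_I\det L_r\,\d r$, where $I$ is the interval of those $r\in(-\pi,\pi)$ for which $L_r$ is positive definite.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $S$ as a graph in a smooth splitting of $M$, and mollify using a partition of unity. The condition $\|B\|\leq1$ is convex in the second derivatives, with coefficients continuous in the $1$-jet. It is therefore preserved up to $o(1)$.

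By (1) and dominated convergence, it is enough to prove (2) and (3) for smooth $S$. Then (2) holds because $\alpha\Id+\beta B$ is a Codazzi tensor.

For (3), let $\lambda_i$ be the eigenvalues of $B$. The Chern--Gauss--Bonnet integrand is $(-2\pi)^{-m}\sum\prod(1+\lambda_i\lambda_j)$, where the sum runs over the partitions of $\{1,\dots,d\}$ into pairs $\{i,j\}$. By Wick's formula, this sum is the expectation of $\prod_i(g_1-\lambda_ig_2)$ for independent standard Gaussian variables $g_1,g_2$. In polar coordinates it equals $\frac{2^mm!}{\pi}\int_0^\pi\det L_r\,\d r$.

(4) Each $z\in\Omega$ is joined to $\tilde S$ by a longest causal geodesic, which is normal to $\tilde S$ and has signed length $r\in(-\pi,\pi)$. Its foot is a local minimum of $f_z$. For almost every $z$ the foot is a point of twice differentiability, so that $L_r\geq0$. We conclude by the area formula.
\end{proof}

\subsection{The cosmological time}

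The \emph{cosmological time} $\tau(z)$ is the supremum of the lengths of past-directed causal curves starting at $z$. The following description is due to Andersson, Barbot, B\'eguin and Zeghib.

\begin{theorem}[\cite{ABBZ}, see also {\cite[Section 3]{Barbot}}]\label{thm:ABBZ}
For $0<t<\pi/2$, the level $\Sigma_t=\{\tau=t\}$ is a Cauchy hypersurface of $M$. Each $z\in\tilde\Sigma_t$ is uniquely of the form
\[z=\cos(t)\,x+\sin(t)\,y~,\]
where $x,y\in\AdS^{d+1}$ are orthogonal, $x$ lies in the past boundary of $\Omega$, and $y^\perp$ is a support hyperplane of $\Omega$ at $x$. For $0<s<\pi/2$, the point $\cos(s)x+\sin(s)y$ lies in $\tilde\Sigma_s$.
\end{theorem}

Near $z$, the function $\tau$ is at least the distance from $x$ and at most the distance from $y^\perp$, with equality at $z$. Hence $\tilde\Sigma_t$ lies locally between two umbilical hypersurfaces, tangent at $z$, of principal curvatures $-\cot(t)$ and $\tan(t)$. These vary continuously with $z$. So $\Sigma_t$ is spacelike and $C^{1,1}$, with principal curvatures in $[-\cot(t),\tan(t)]$.

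From now on $\Sigma:=\Sigma_{\pi/4}$. Its shape operator satisfies $\|B\|\leq1$. On $\tilde\Sigma$ we have $x=(z-N)/\sqrt2$ and $y=(z+N)/\sqrt2$, so
\[\d x=\tfrac1{\sqrt2}(\Id+B)\qquad\text{and}\qquad \d y=\tfrac1{\sqrt2}(\Id-B)\]
are commuting non-negative endomorphisms of $T\Sigma$. Put
\[D_t:=\cos(t)\,\d x+\sin(t)\,\d y=L_{t-\pi/4}~,\qquad \det D_t=\sum_{j=0}^dw_j\cos^j(t)\sin^{d-j}(t)~.\]
The coefficients $w_j$ are non-negative. Define
\[W_j:=\int_\Sigma w_j~,\qquad \beta_j:=\int_0^{\pi/2}\cos^j(t)\sin^{d-j}(t)\,\d t~.\]
Note that $\beta_0=c_d/2$ and $\beta_1=1/d$. By Theorem \ref{thm:ABBZ} and the area formula,
\begin{equation}\label{eq:steiner}
\Vol\{\tau<t\}=\int_\Sigma\int_0^t\det D_s\,\d s\quad(t\leq\tfrac\pi2)~,\qquad a(M)=W_0~.
\end{equation}
If $\Gamma$ is word-hyperbolic, then $y$ is a Lipschitz map from $\Sigma$ onto the future boundary of the convex core \cite{ABBZ,Barbot}. Its Jacobian is $w_0$ and its fibres are connected. So $W_0$ is the volume of that boundary, as stated in the introduction.

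For even $d$, Lemma \ref{lem:formulas}(3) becomes
\begin{equation}\label{eq:GB}
\kappa_d\,|\chi(M)|=2\sum_{j\text{ even}}\beta_jW_j~.
\end{equation}

\subsection{The Fuchsian and split cases}

In a Fuchsian manifold only $W_0$ is non-zero, and $\Vol(M)=c_dW_0$. In a split manifold of type $(p,q)$ only $W_p$ is non-zero, and $\Vol(M)=\beta_pW_p$. Here is a converse.

\begin{lemma}\label{lem:rigidity}
If $W_j=0$ for all odd $j$, then $M$ is Fuchsian or split of type $(p,d-p)$ with $p$ even.
\end{lemma}

\begin{proof}
At each point, $\det D_t$ is a product of non-zero linear forms in $\cos(t),\sin(t)$ with non-negative coefficients. So the indices $j$ with $w_j\neq0$ form an interval. By hypothesis, this interval is a single even integer almost everywhere. Thus almost every point lies in one of the sets $A_j$, with $j$ even, where $B$ has the eigenvalue $1$ with multiplicity $j$ and the eigenvalue $-1$ with multiplicity $d-j$.

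Let $\pi_\pm$ be the spectral projections. On $A_j$,
\[\cof(u\pi_++v\pi_-)=u^{j-1}v^{d-j}\pi_++u^jv^{d-j-1}\pi_-~.\]
By Lemma \ref{lem:formulas}(2), the coefficient of each monomial in $u,v$ is weakly divergence-free on $\Sigma$. Since only even $j$ occur, $\mathbf 1_{A_j}\pi_+$ and $\mathbf 1_{A_j}\pi_-$ are such coefficients. Their sum $\mathbf 1_{A_j}\Id$ is then divergence-free, so $\mathbf 1_{A_j}$ is constant. Hence one set $A_p$ has full measure. In particular $\Sigma$ has constant mean curvature, and it is smooth by elliptic regularity.

The tensor $\nabla B$ is totally symmetric by Codazzi's equation. Since $B^2=\Id$, it vanishes whenever two of its three arguments lie in the same eigenspace of $B$. Therefore $\nabla B=0$. For a vector field $Y$ in the image of $\pi_+$, the derivative of $Y$ in $\RR^{d,2}$ along $X$ is $\nabla_XY+\sqrt2\la X,Y\ra x$. So the subspace $\RR x\oplus\mathrm{im}(\pi_+)$ is constant. It follows that $\tilde\Sigma=(\HH^p+\HH^{d-p})/\sqrt2$ for an orthogonal splitting $\RR^{p,1}\oplus\RR^{d-p,1}$. Thus $M$ is Fuchsian if $p\in\{0,d\}$, and split otherwise.
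\end{proof}

\section{A Morse inequality for the volume}\label{sec:morse}

In this section we bound the volume from below using an arbitrary Cauchy hypersurface. The idea is that the volume counts the global minima of the functions $f_z$, while each of the other local minima is cancelled by a critical point of index $1$. Since $f_z$ need not be proper, the cancellation requires a mass transport argument.

For a symmetric endomorphism $L$, put $\detone L:=\det L$ if $L$ has at most one negative eigenvalue, counted with multiplicity, and $\detone L:=0$ otherwise. This is a continuous function of $L$.

\begin{prop}\label{prop:morse}
Let $S$ be a smooth spacelike Cauchy hypersurface of $M$, and let $0<T<\pi/2$. The set $M_T$ of points at Lorentzian distance less than $T$ from $S$ satisfies
\[\Vol(M_T)\geq\int_S\int_{-T}^T\detone L_r\,\d r~.\]
\end{prop}

\begin{proof}
Let $\mathcal C_k$ be the set of pairs $(z,p)$, where $z\in\AdS^{d+1}$ and $p\in\tilde S$ is a non-degenerate critical point of $f_z$ of index $k$ with $f_z(p)>\cos(T)$. Pull back the volume of $\AdS^{d+1}$ by the local diffeomorphism $(z,p)\mapsto z$, and let $\mu$ be the induced measure on $\Gamma\backslash\mathcal C_k$. It is finite, and the inequality to be proved reads
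\[\Vol(M_T)\geq\mu(\Gamma\backslash\mathcal C_0)-\mu(\Gamma\backslash\mathcal C_1)~.\]
We use the following principle. An equivariant measurable map between such sets of pairs which does not change $z$ preserves the measure, counted with multiplicity.

For almost every $z$, the function $f_z$ is Morse, by Sard's theorem. Its critical values are also distinct for almost every $z$. Indeed, the difference between the values at two non-degenerate critical points $p\neq p'$ has differential $-\la\d z,p-p'\ra$, and this is non-zero because $p-p'$ is spacelike. We consider only such $z$, and write $f=f_z$.

For $(z,p)\in\mathcal C_0$ and $s>f(p)$, let $U_s(p)$ be the component of $\{f<s\}$ that contains $p$. Define
\[s(p):=\sup\{s\mid U_s(p)\text{ is bounded and }f\geq f(p)\text{ on }U_s(p)\}~.\]
Then $s(p)>f(p)$. When $s(p)\leq1$ we write $U(p):=U_{s(p)}(p)$. This is the union of the $U_s(p)$ for $s<s(p)$, so $f\geq f(p)>0$ on it. There are three cases.\\

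{\bf First case: $s(p)>1$.}
By \eqref{eq:gradient}, $|\nabla f|$ is bounded away from zero on $\{f\geq s\}$ for each $s>1$. The gradient flow then shows that $\{f<s\}$ is connected for $s>1$. So $p$ is the global minimum of $f$, and it is determined by $z$.

As $f>0$ on $\tilde S$, we have $\la z,\xi\ra\leq0$ on $\Lambda$. Hence $z\in\Omega$, up to a null set. As $f>\cos(T)$, the distance from $z$ to $\tilde S$ is less than $T$. The pairs of this case therefore have measure at most $\Vol(M_T)$.\\

{\bf Second case: $s(p)\leq1$ and $U(p)$ is bounded.}
We claim that $\partial U(p)$ contains a critical point of index $1$ which joins $U(p)$ to another component of $\{f<s(p)\}$. Otherwise, by the Morse lemma, $\overline{U(p)}$ has a compact neighbourhood $V$ with $V\cap\{f\leq s(p)\}=\overline{U(p)}$. Then $U_s(p)\subset V$ for $s$ slightly larger than $s(p)$, contrary to the definition of $s(p)$.

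We assign this critical point to $p$. Its value is $s(p)>\cos(T)$, so it defines an element of $\mathcal C_1$. Suppose that it is also assigned to $p'$, with $f(p')>f(p)$. Then it joins the two bounded sets $U(p)$ and $U(p')$. The same argument, applied to a neighbourhood of $\overline{U(p)}\cup\overline{U(p')}$, again contradicts the definition of $s(p)$. So the assignment is injective, and the pairs of this case have measure at most $\mu(\Gamma\backslash\mathcal C_1)$.\\

{\bf Third case: $s(p)\leq1$ and $U(p)$ is unbounded.}
It remains to see that these pairs form a null set. We make three observations.

(a) \emph{For fixed $z$, the unbounded sets $U(p)$ are pairwise disjoint.} If two of them meet, then one contains the other, say $U(p)\subset U(p')$ with $s(p)\leq s(p')$. If $s(p)=s(p')$, the sets coincide and $p=p'$. If $s(p)<s(p')$, then $U(p)\subset U_s(p')$ for some $s<s(p')$. This is impossible, since $U_s(p')$ is bounded.

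(b) \emph{There is $R$, depending only on $S$, such that $|\nabla f|\leq R$ on $U(p)$.} Let $q\in U(p)$, and suppose that $\rho:=|\nabla f(q)|\geq1$. Since $0<f(q)<1$, equation \eqref{eq:gradient} shows that $z/\rho$ is bounded in an orthonormal frame adapted to $\tilde S$ at $q$. By cocompactness, the Hessian of $f/\rho$ is bounded on the unit ball around $q$ by a constant $K\geq1$ depending only on $S$. Along the geodesic leaving $q$ in the direction $-\nabla f$, the function $f$ thus decreases during a time $1/2K$, by at least $\rho/4K$ in total. This arc stays in $U(p)$, where $f>0$. Hence $\rho\leq4K$.

(c) Cover $S$ by finitely many small smooth balls, and consider the boundary spheres $Q$ of their lifts. Let $\mathcal Q$ be the set of triples $(z,Q,q)$ such that $q$ is a critical point of $f_z|_Q$ with $0\leq f_z(q)\leq1$ and $|\nabla f_z(q)|\leq R$. Modulo $\Gamma$, this is a compact subset of the $(d+1)$-dimensional manifold defined by $z\perp T_qQ$. By the area formula, \emph{$\Gamma\backslash\mathcal Q$ has finite measure} for the pull-back of the volume by $z$.

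Now an unbounded set $U(p)$ meets infinitely many spheres $Q$. For each of them it contains a local minimum of $f|_Q$, which gives an element of $\mathcal Q$ by (b). By (a), an element of $\mathcal Q$ arises in this way from at most one pair $(z,p)$. So a subset of $\Gamma\backslash\mathcal Q$ maps onto the pairs of the third case, without changing $z$ and with infinite multiplicity everywhere. By (c), these pairs form a null set.
\end{proof}

\section{Comparison with the Fuchsian and split cases}\label{sec:comparison}

We now apply Proposition \ref{prop:morse} to the levels of the cosmological time. The elementary inequality below is the one used to derive algebraic Morse inequalities from the holomorphic ones, see \cite{Tra}.

\begin{lemma}\label{lem:algebraic}
For $0<r<\pi/2$, we have almost everywhere on $\Sigma$
\[\detone D_{\pi/2+r}\geq w_0\cos^d(r)-w_1\sin(r)\cos^{d-1}(r)~.\]
\end{lemma}

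\begin{proof}
We have $D_{\pi/2+r}=\cos(r)\d y-\sin(r)\d x$. By continuity we may assume that $\d y$ is invertible. Dividing by $w_0\cos^d(r)$, we must show that
\[\detone\mathrm{diag}(1-\mu_1,\dots,1-\mu_d)\geq1-\textstyle\sum_i\mu_i\qquad\text{for }\mu_i\geq0~.\]
If two of the $\mu_i$ exceed $1$, the left side is zero and the right side is negative. Otherwise, say $\mu_i\leq1$ for $i\geq2$. Then $\prod_{i\geq2}(1-\mu_i)=1-\sigma$ with $0\leq\sigma\leq\sum_{i\geq2}\mu_i$, and $(1-\mu_1)(1-\sigma)\geq1-\mu_1-\sigma$.
\end{proof}

\begin{prop}\label{prop:key}
Every MGHC anti-de Sitter manifold satisfies
\[\Vol(M)\geq c_dW_0+\sum_{j=2}^d\beta_jW_j~,\]
and the inequality is strict if $W_1>0$.
\end{prop}

\begin{proof}
Fix $0<r_0<\pi/2$, and choose $0<T<t_0<\pi/2$ with $t_0+T=\pi/2+r_0$. Approximate $\Sigma_{t_0}$ by smooth hypersurfaces $S_k$ as in Lemma \ref{lem:formulas}(1). Given $\delta>0$, the hypersurface $S_k$ lies in $\{\tau>t_0-\delta\}$ for large $k$. By Theorem \ref{thm:ABBZ}, the points with $\tau<t_0-T-\delta$ are then at distance at least $T$ from $S_k$.

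We add their volume, given by \eqref{eq:steiner}, to the bound of Proposition \ref{prop:morse} for $S_k$. Letting $k\to\infty$ and then $\delta\to0$, we get
\[\Vol(M)\geq\int_\Sigma\int_0^{\pi/2+r_0}\detone D_t\,\d t~.\]
Here we used that the operator $L_r$ of $\Sigma_{t_0}$ is $D_{t_0+r}D_{t_0}^{-1}$, and that $D_t$ is positive definite for $0<t<\pi/2$. Lemma \ref{lem:algebraic} now gives
\[\Vol(M)\geq\sum_{j=0}^d\beta_jW_j+\int_0^{r_0}\cos^{d-1}(r)\big(W_0\cos(r)-W_1\sin(r)\big)\,\d r~.\]
As $r_0\to\pi/2$, the last integral tends to $\beta_0W_0-\beta_1W_1$, which proves the inequality. If $W_1>0$, the integrand is negative near $\pi/2$. Some $r_0<\pi/2$ then gives a strictly better bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $a(M)=W_0$, the first inequality follows from Proposition \ref{prop:key}. Equality forces $W_j=0$ for all $j\geq1$. Then $\d x=0$, so $\Gamma$ fixes the point $x$ and $M$ is Fuchsian.

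For even $d$, equation \eqref{eq:GB} gives
\[\tfrac12\kappa_d|\chi(M)|+\tfrac12c_d\,a(M)=c_dW_0+\sum_{j\geq2\text{ even}}\beta_jW_j~.\]
So the second inequality also follows from Proposition \ref{prop:key}. Equality forces $W_j=0$ for all odd $j$, and Lemma \ref{lem:rigidity} applies. Conversely, the volumes given before that lemma show that equality holds in the listed cases.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:conj}]
Parts (1) and (2) follow from Theorem \ref{thm:main}, after reversing time if necessary.

For (3), the bent manifold has a piecewise totally geodesic Cauchy hypersurface isometric to $\mathcal H$. Near a bending wall, it is parametrized in $\RR^{d-1,1}\oplus\RR^{1,1}$ by
\[(u,s)\longmapsto\sqrt{1+\la\gamma(s),\gamma(s)\ra}\;u+\gamma(s)~,\qquad u\in\HH^{d-1}~,\]
where the curve $\gamma$ consists of two spacelike rays issuing from the origin of $\RR^{1,1}$. Round off the corner of $\gamma$, and rescale the rounded curve by $\delta$. We obtain a smooth Cauchy hypersurface, which is totally geodesic outside a region of volume $O(\delta)$. In that region, one principal curvature is $O(1/\delta)$ and the others are $O(\delta)$.

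Fix $T<\pi/2$. For small $\delta$ and $|r|<T$, the operator $L_r$ has at most one negative eigenvalue. The integral $\int_{-T}^T\det L_r\,\d r$ involves only the elementary symmetric functions of $B$ of even degree, and these are bounded. Letting $\delta\to0$ in Proposition \ref{prop:morse}, we get $\Vol(M)\geq\Vol(\mathcal H)\int_{-T}^T\cos^d(r)\,\d r$. Finally let $T\to\pi/2$.
\end{proof}

\section{Manifolds of small volume}\label{sec:examples}

In this section $d\geq4$ is even. We build Cauchy hypersurfaces out of pieces of split and Fuchsian ones, and use them to prove Theorem \ref{thm:euler}.

\subsection{A local model}

Write $\RR^{d,2}=\RR^{2,1}\oplus\RR^{d-2,1}$, and let $P\subset\HH^2\subset\RR^{2,1}$ be a convex polygon, possibly unbounded. For $w\in\HH^2$, let $x$ be the nearest point of $P$ and $s$ the distance from $w$ to $x$. For $u\in\HH^{d-2}\subset\RR^{d-2,1}$, set
\[y:=w+\cosh(s)(u-x)~,\qquad z:=\frac{x+y}{\sqrt2}~,\qquad N:=\frac{y-x}{\sqrt2}~.\]
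Thus $y=\cosh(s)u+\sinh(s)\nu$, where $\nu$ is an outward unit normal to $P$ at $x$.

The parameter space is cut into regions \emph{of type} $j=2,1,0$, according to whether $x$ lies in the interior of $P$, on a side, or at a vertex. On a region of type $j$, the pair $(x,y)$ ranges over a domain of $\HH^j\times\HH^{d-j}$, where the two factors span orthogonal subspaces. There $z$ is a spacelike immersion with unit normal $N$.

Where $s>0$, adjacent regions lie on opposite sides of their common boundary. Near $s=0$, the map $\sqrt2\,z=w+u+(\cosh(s)-1)(u-x)$ differs from the immersion $w+u$ by a term with small Lipschitz constant. So $z$ parametrizes a Lipschitz hypersurface. Its normal $N$ is Lipschitz, so it is spacelike and $C^{1,1}$.

\begin{lemma}\label{lem:model}
Suppose that $M$ has a Cauchy hypersurface which is everywhere locally of this form. Let $V_j$ be the total volume of the regions of type $j$, for the product metric of $\HH^j\times\HH^{d-j}$. Then
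\[\Vol(M)\leq c_dV_0+\tfrac1dV_1+\beta_2V_2~,\qquad \kappa_d|\chi(M)|=c_dV_0+2\beta_2V_2~.\]
\end{lemma}

\begin{proof}
On a region of type $j$, the Jacobian of the normal exponential map with respect to the product metric is $\cos^j(t)\sin^{d-j}(t)$, where $t=r+\pi/4$. The interval $I$ corresponds to $0<t<\pi$ if $j=0$, and to $0<t<\pi/2$ otherwise. Apply parts (4) and (3) of Lemma \ref{lem:formulas}.
\end{proof}

\subsection{A family of Coxeter groups}\label{ss:coxeter}

Let $G_n$ be the Coxeter group with generators $s_1,\dots,s_6$ and linear diagram $[n,3,3,3,n]$, where $n$ is large. Its minimal infinite special subgroups are the hyperbolic triangle groups $\la s_1,s_2,s_3\ra$ and $\la s_4,s_5,s_6\ra$. They do not commute, so $G_n$ is word-hyperbolic by Moussong's criterion \cite{Davis}.

Let $e_1,\dots,e_6$ be the simple roots in the geometric representation. Let $E_k$ be the span of $e_1,\dots,e_k$, and $\delta_k$ the Gram determinant of these vectors. We have $\delta_2=\sin^2(\pi/n)$ and
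\[(\delta_3,\delta_4,\delta_5,\delta_6)\longrightarrow(-\tfrac14,-\tfrac14,-\tfrac3{16},\tfrac1{16})\qquad(n\to\infty)~.\]
Hence $E_6\cong\RR^{4,2}$, and $E_k\cong\RR^{k-1,1}$ for $k=3,4,5$.

The inequalities $\la\cdot,e_i\ra\leq0$, for $1\leq i\leq 6$, define a polytope $F_0$ in $\HH^4\subset E_5$. Its dihedral angles are those of the diagram, except for the angle $\theta$ between the facets $5$ and $6$, which is given by
\[\cos^2(\theta)=\frac{\delta_5}{\delta_4}=1-\frac{\delta_3}{4\delta_4}~.\]
Since $\delta_4=\delta_3-\delta_2/4$, we have $\theta<\pi/6$ and $\theta\to\pi/6$. By Vinberg's description of acute-angled polytopes \cite{Vin}, $F_0$ is compact and is combinatorially a product of two triangles. Its faces correspond to the finite special subgroups of $G_n$. So the translates of $F_0$ glue to a manifold $S$, on which $G_n$ acts properly and cocompactly \cite{Davis}, and which maps equivariantly to $\AdS^5$.

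Let $F_1=F_0\cap E_4$ be the facet $6$, and $F_2=F_0\cap E_3$ its intersection with the facet $5$. In the hyperbolic plane of $E_3^\perp$, the inequalities $\la\cdot,e_i\ra\leq0$ for $i=4,5,6$ define a triangle $\Delta$ with angles $\pi/n$, $\pi/2$ and $\pi/2-\theta$. Its vertex $x_0$ of angle $\pi/2-\theta$ is orthogonal to $E_5$. Its side $\sigma=\Delta\cap e_4^\perp$ is orthogonal to $E_4$, and has length $\ell$ with
\[\cosh(\ell)=\cos(\pi/n)/\cos(\theta)~.\]
The translates of $\Delta$ under $\la s_5,s_6\ra$ form a regular $n$-gon $P$.

The outward normal cone of $P$ at $x_0$ is spanned by $e_4'$ and $s_5e_4'$, where $e_4'$ is the projection of $e_4$ to $E_3^\perp$. Its half defined by $\la\cdot,e_5\ra\leq0$ is exactly the wedge formed by $F_0$ along $F_2$. So, near $F_2$, the hypersurface $S$ is the image of the map $y$ of the local model associated with $P$. Near the other points of $F_1$, it is bent along $E_4$ as in the model along a side of $P$. Near the remaining points of $F_0$ it is totally geodesic, since $s_1,\dots,s_5$ preserve $E_5$.

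The corresponding points $z$ therefore form an equivariant $C^{1,1}$ spacelike hypersurface, which is locally of the form above. A fundamental domain consists of the three pieces
\[\{x_0\}\times F_0~,\qquad\sigma\times F_1~,\qquad\Delta\times F_2~.\]
Choose a torsion-free subgroup of finite index $k_n$ in $G_n$ contained in $\SO_0(4,2)$, and let $M_n$ be the resulting MGHC manifold.

\begin{prop}\label{prop:coxeter}
For large $n$, we have $\Vol(M_n)<\frac34\kappa_4\,\chi(M_n)$.
\end{prop}

\begin{proof}
The areas of $\Delta$ and of $F_2$ both tend to $\pi/6$, and $\ell\to\frac12\log3$. The $24$ translates of $F_1$ under $\la s_2,s_3,s_4\ra$ form a regular truncated tetrahedron with dihedral angles $2\pi/n$. Its volume tends to the volume $v_8=3.6638\ldots$ of the regular ideal octahedron. Thus
\[\frac{V_2}{k_n}\longrightarrow\frac{\pi^2}{36}~,\qquad\frac{V_1}{k_n}\longrightarrow\frac{v_8\log3}{48}~.\]
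Next, $\chi(M_n)/k_n$ is the sum of $(-1)^{|J|}/|\la J\ra|$ over the sets $J$ of generators which generate a finite group. Grouping the terms by $|J|$, we find that it tends to
\[1-3+3-\tfrac{13}{12}+\tfrac{11}{120}=\tfrac1{120}~.\]
Since $\beta_2=\pi/16$ and $\kappa_4=\pi^3/2$, Lemma \ref{lem:model} gives
\[\frac{\Vol(M_n)}{\kappa_4\,\chi(M_n)}\leq1-\frac{\beta_2V_2-V_1/4}{\kappa_4\,\chi(M_n)}\longrightarrow\frac7{12}+\frac{5v_8\log3}{4\pi^3}=0.7456\ldots\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:euler}]
The inequality, and the equality for quotients of $\HH^p\times\HH^q$, follow from Theorem \ref{thm:main}. The last claim is Proposition \ref{prop:coxeter}.

Let $C=\partial(X\times Y)=(X\times\partial Y)\cup(\partial X\times Y)$. Take for $P$ the universal cover of $Y$, which has no vertices. The local model provides charts on $C$ in which $\partial X\times Y$ is of type $2$ and $X\times\partial Y$ is of type $1$. Two such charts differ locally by a unique element of $\mathrm O(d,2)$. They therefore develop to an equivariant spacelike immersion of the universal cover of $C$. For the resulting manifold $M$ we have $V_0=0$, so Lemma \ref{lem:model} gives
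\[\Vol(M)\leq\tfrac12\kappa_d|\chi(C)|+\tfrac1d\Vol(X)\,\mathrm{length}(\partial Y)~.\]
The hyperbolic structure of $Y$ can be chosen with arbitrarily short boundary, and the result follows.
\end{proof}

\section{Collapse and finiteness}\label{sec:finite}

In this section $d\geq4$. The proof of Theorem \ref{thm:finite} rests on the fact that a hypersurface with $\|B\|\leq1$ has sectional curvature in $[-2,0]$. For such a hypersurface we have $\det L_r\geq(\cos r-|\sin r|)^d$ when $|r|<\pi/4$. In particular \eqref{eq:steiner} gives
\begin{equation}\label{eq:compare}
\Vol(M)\geq b_d\,\vol(\Sigma)
\end{equation}
with $b_d>0$. Moreover, the Gauss map $z\mapsto\mathrm{span}(z,N)$ to the symmetric space of $\SO_0(d,2)$ is Lipschitz, with a constant depending only on $d$.

For $\gamma\in\Gamma$, let $H(\gamma)\in\mathfrak{so}(d,2)$ be the logarithm of the hyperbolic part of its Jordan decomposition.

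\begin{lemma}\label{lem:nilpotent}
Every virtually nilpotent subgroup of $\Gamma$ is virtually abelian of rank at most $2$. If $A\subset\Gamma$ is abelian, then $H$ extends to a linear injection of $A\otimes\RR$ into a Cartan subspace.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:formulas}(1), the metric of $\Sigma$ is a uniform limit of smooth metrics with curvature in $[-2-o(1),o(1)]$. Their injectivity radii are bounded below, by Cheeger's lemma \cite{Cheeger}. Hence $\Sigma$ is locally CAT(0), and $\tilde\Sigma$ is CAT(0).

By the solvable subgroup theorem and the flat torus theorem \cite[Chapter II.7]{BH}, a virtually nilpotent subgroup is finitely generated and virtually abelian, and translation length defines a norm on $A\otimes\RR$. The distance on $\tilde\Sigma$ satisfies $\cosh\mathrm{dist}(z,z')\leq-\la z,z'\ra$, see \cite[Section 2.2]{MV}. So the translation length of $\gamma$ is at most the spectral radius of $H(\gamma)$, and $H$ is injective on $A\otimes\RR$. Finally, $\SO_0(d,2)$ has real rank $2$.
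\end{proof}

\begin{prop}\label{prop:gap}
There is $\varepsilon_d>0$ such that every $M$ with $\Vol(M)<\varepsilon_d$ is split of type $(d-1,1)$, up to reversing time.
\end{prop}

\begin{proof}
For $z\in\tilde\Sigma$, let $\Gamma_z$ be the group generated by the elements that move $z$ by less than $\epsilon$. We choose $\epsilon=\epsilon(d)$ so that $\Gamma_z$ is virtually nilpotent, using the Gauss map and the Margulis lemma \cite{BGS}. If some $\Gamma_z$ is trivial, then $\Sigma$ contains an embedded ball of radius $\epsilon/2$, and \eqref{eq:compare} bounds $\Vol(M)$ from below. We may thus assume that each $\Gamma_z$ has rank $1$ or $2$.\\

{\bf An action on a tree.}
We have $\Gamma_z\subset\Gamma_{z'}$ for $z'$ near $z$. So the set $U$ where the rank is $2$ is open, and the commensurability class of $\Gamma_z$ is locally constant both on $U$ and on its complement $Z$. Let $U'$ be a thin invariant open neighbourhood of $Z$. By cocompactness, the class is constant on the part of $Z$ contained in each component of $U'$.

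Consider the graph whose vertices are the components of $U$ and of $U'$, and whose edges are the components of $U\cap U'$. It is a tree, because $\tilde\Sigma$ is simply connected. The stabilizer of a component of $U$ or of $U\cap U'$ commensurates an abelian group of rank $2$. By Lemma \ref{lem:nilpotent} it normalizes a Cartan subspace. It therefore acts properly on a flat $\RR^2$, and has cohomological dimension at most $2$.

Since $\Gamma$ has cohomological dimension $d\geq4$, the stabilizer $\Gamma'$ of some component of $U'$ has cohomological dimension $d$. This group commensurates an infinite cyclic group $\la\gamma\ra$. After passing to a subgroup of index at most $2$, it centralizes $H(\gamma)\neq0$.\\

{\bf The splitting.}
Let $\lambda_1\geq\lambda_2\geq0$ be the two largest eigenvalues of $H(\gamma)$. The symmetric space of its centralizer is $\RR^2$ if $\lambda_1>\lambda_2>0$, is $\RR\times\HH^2$ if $\lambda_1=\lambda_2$, and is $\RR\times\HH^{d-1}$ if $\lambda_2=0$. By dimension, only the last case is possible, and $\Gamma'$ is a cocompact lattice in $\mathrm O(1,1)\times\mathrm O(d-1,1)$.

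Let $l$ be an isotropic line in either factor. By cocompactness, $\Gamma'$ contains a sequence that stays at bounded distance from a one-parameter group of translations of that factor with attracting line $l$. Applying it to a generic point of $\Omega$, we see that $\Lambda$ contains a ray of $l$. As products on $\Lambda$ are non-positive, $\Lambda$ contains one half of the light cone of each factor. For the same reason, it is contained in the sphere at infinity of the corresponding split domain. Being a sphere of the same dimension, it is equal to it.
\end{proof}

For word-hyperbolic groups the curvature can be made strictly negative. The construction, by pushing a convex hypersurface to distance $\pi/4$, appears for $d=2$ in \cite{BBZ}.

\begin{lemma}\label{lem:negative}
If $\pi_1(M)$ is word-hyperbolic, then $M$ has a smooth Cauchy hypersurface $S$ with $\|B\|<1$ and $b_d\vol(S)\leq\Vol(M)$.
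\end{lemma}

\begin{proof}
By \cite[Theorem 1.4]{Barbot} the sphere $\Lambda$ is acausal. So $M$ contains a smooth Cauchy hypersurface $S_0$ with positive definite shape operator \cite[Section 3]{MST}. For $y\in\tilde S_0$, put $x:=-N(y)$. By convexity $\la x,\xi\ra\leq0$ on $\Lambda$, so $\cos(t)x+\sin(t)y\in\Omega$ for $0<t\leq\pi/2$.

For each such $t$, these points form a compact spacelike hypersurface of $M$, regularly homotopic to $S_0$ through spacelike hypersurfaces. It is therefore a Cauchy hypersurface. These hypersurfaces move towards the future as $t$ increases, so they are pairwise disjoint. Let $S$ be the one with $t=\pi/4$. Its principal curvatures are $(\lambda-1)/(\lambda+1)$, where $\lambda>0$ runs over those of $S_0$. Its normal exponential map embeds $S\times(-\pi/4,\pi/4)$ in $M$, which gives the volume bound.
\end{proof}

We can now finish the proof of the last theorem.

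\begin{proof}[Proof of Theorem \ref{thm:finite}]
(1) In a split manifold of type $(d-1,1)$, conjugating the holonomy by a dilation of the factor $\HH^1=\RR$ multiplies the volume by an arbitrary positive constant. The other half of the statement is Proposition \ref{prop:gap}.

(2) The hypersurface $S$ of Lemma \ref{lem:negative} has curvature in $(-2,0)$ and volume at most $V/b_d$. Gromov \cite[1.2]{Gromov} proved that a closed manifold of dimension $d\geq4$ with curvature in $[-1,0)$ has volume at least $C_d(1+\mathrm{diam}^{1/3})$, where $C_d>0$. So the diameter of $S$ is bounded above and its volume is bounded below. By Cheeger's theorem \cite{Cheeger}, there are finitely many diffeomorphism types for $S$, and hence for $M\cong S\times\RR$.

(3) Let $M_k$ be a minimizing sequence, with hypersurfaces $S_k$ given by Lemma \ref{lem:negative}. By the bounds above and \cite{Peters}, after extraction the $S_k$ are uniformly bi-Lipschitz diffeomorphic to a fixed manifold $S$. The Gauss maps are uniformly Lipschitz. So, after conjugation and extraction, the holonomies $\rho_k\colon\pi_1(S)\to\SO_0(d,2)$ converge to a representation $\rho$. By \cite[Theorem 1.2]{Barbot}, $\rho$ is the holonomy of a MGHC manifold $M_\infty$.

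Let $K\subset M_\infty$ be a compact slab foliated by smooth spacelike Cauchy hypersurfaces. For large $k$, the Ehresmann--Thurston principle gives anti-de Sitter structures on $K$ with holonomy $\rho_k$ which converge to the initial one. Their leaves remain spacelike, so their interiors are globally hyperbolic. Their maximal extensions are the $M_k$, since these are determined by their holonomies \cite{Barbot}. Hence $M_\infty$ is diffeomorphic to $M_k$, and $\Vol(K)\leq\lim\Vol(M_k)=v(C)$. Exhausting $M_\infty$ by such slabs, we obtain $\Vol(M_\infty)=v(C)$.
\end{proof}

\begin{thebibliography}{ABBZ12}

\bibitem[ABBZ12]{ABBZ} L. Andersson, T. Barbot, F. B\'eguin, A. Zeghib, \emph{Cosmological time versus CMC time in spacetimes of constant curvature}, Asian J. Math. 16 (2012).

\bibitem[BGS85]{BGS} W. Ballmann, M. Gromov, V. Schroeder, \emph{Manifolds of nonpositive curvature}, Birkh\"auser, 1985.

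\bibitem[Bar15]{Barbot} T. Barbot, \emph{Deformations of Fuchsian AdS representations are quasi-Fuchsian}, J. Differential Geom. 101 (2015).

\bibitem[BBZ11]{BBZ} T. Barbot, F. B\'eguin, A. Zeghib, \emph{Prescribing Gauss curvature of surfaces in 3-dimensional spacetimes}, Ann. Inst. Fourier 61 (2011).

\bibitem[B+12]{survey} T. Barbot, F. Bonsante, J. Danciger, W. Goldman, F. Gu\'eritaud, F. Kassel, K. Krasnov, J.-M. Schlenker, A. Zeghib, \emph{Some open questions on anti-de Sitter geometry}, arXiv:1205.6103.

\bibitem[BB09]{BB} R. Benedetti, F. Bonsante, \emph{Canonical Wick rotations in 3-dimensional gravity}, Mem. Amer. Math. Soc. 198 (2009).

\bibitem[BST17]{BST} F. Bonsante, A. Seppi, A. Tamburelli, \emph{On the volume of anti-de Sitter maximal globally hyperbolic three-manifolds}, Geom. Funct. Anal. 27 (2017).

\bibitem[BH99]{BH} M. Bridson, A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

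\bibitem[Che70]{Cheeger} J. Cheeger, \emph{Finiteness theorems for Riemannian manifolds}, Amer. J. Math. 92 (1970).

\bibitem[CF06]{CF} A. Connes, T. Fack, \emph{Morse inequalities for foliations}, in $C^*$-algebras and elliptic theory, Birkh\"auser, 2006.

\bibitem[Dav08]{Davis} M. Davis, \emph{The geometry and topology of Coxeter groups}, Princeton Univ. Press, 2008.

\bibitem[Dem85]{Dem} J.-P. Demailly, \emph{Champs magn\'etiques et in\'egalit\'es de Morse pour la $d''$-cohomologie}, Ann. Inst. Fourier 35 (1985).

\bibitem[Gro78]{Gromov} M. Gromov, \emph{Manifolds of negative curvature}, J. Differential Geom. 13 (1978).

\bibitem[JM87]{JM} D. Johnson, J. Millson, \emph{Deformation spaces associated to compact hyperbolic manifolds}, in Discrete groups in geometry and analysis, Birkh\"auser, 1987.

\bibitem[LM19]{LM} G.-S. Lee, L. Marquis, \emph{Anti-de Sitter strictly GHC-regular groups which are not lattices}, Trans. Amer. Math. Soc. 372 (2019).

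\bibitem[MV23]{MV} F. Mazzoli, G. Viaggi, \emph{Volume, entropy, and diameter in $\mathrm{SO}(p,q+1)$-higher Teichm\"uller spaces}, arXiv:2312.17137.

\bibitem[Mes07]{Mess} G. Mess, \emph{Lorentz spacetimes of constant curvature}, Geom. Dedicata 126 (2007).

\bibitem[MST23]{MST} D. Monclair, J.-M. Schlenker, N. Tholozan, \emph{Gromov--Thurston manifolds and anti-de Sitter geometry}, arXiv:2310.12003.

\bibitem[MT26]{MT} G. Mondello, N. Tholozan, \emph{Minimizing the volume of globally hyperbolic anti-de Sitter $3$-manifolds}, arXiv:2602.14806.

\bibitem[Pet87]{Peters} S. Peters, \emph{Convergence of Riemannian manifolds}, Compositio Math. 62 (1987).

\bibitem[Tra95]{Tra} S. Trapani, \emph{Numerical criteria for the positivity of the difference of ample divisors}, Math. Z. 219 (1995).

\bibitem[Vin85]{Vin} E. Vinberg, \emph{Hyperbolic reflection groups}, Russian Math. Surveys 40 (1985).

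\end{thebibliography}

\end{document}
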